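\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\mcon}{\overset{-}{\longleftrightarrow}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\rad}{rad}

\title[Near-critical Potts models in a field]{Uniform Ornstein--Zernike asymptotics for near-critical planar Potts models in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
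We consider the $q$-state Potts model on $\ZZ^2$, for $q=2,3,4$, with external field $h\geq0$. We prove Ornstein--Zernike asymptotics for the truncated two-point function, in all directions, with an error that is uniform as the critical point is approached. For all three models this covers the critical isotherm and the zero-field high-temperature phase, together with scaling regions around them. For the Ising model it covers the whole near-critical phase diagram outside a cusp around the coexistence line, where the formula is known to fail. We also find the order of the mass and a uniform gap above it. The proof uses FK methods and applies to every real $q\in[2,4]$.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Overview}
Camia, Jiang and Newman \cite{CJN} showed by FK methods that the critical Ising model on $\ZZ^2$ in a field $H\in(0,1]$ satisfies
\begin{equation}\label{eq:old}
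\langle\sigma_0;\sigma_x\rangle\geq cH^{2/15}e^{-CH^{8/15}|x|}\quad\text{for }|x|\geq CH^{-8/15}.
\end{equation}
An upper bound with a different constant in the exponent was proved in \cite{CJN20}, and again in \cite{KR22,JK25}. Sharp results are available in three settings. Ott \cite{Ott20} proved Ornstein--Zernike (OZ) asymptotics for the Ising model in a fixed field. Jiang and Klausen \cite{JK26} proved them, together with an upper mass gap, for its continuum limit at $\beta_c$. D'Alimonte and Manolescu \cite{DM25} proved OZ bounds, up to constants but uniformly near criticality, for subcritical FK percolation with $1\le q<4$ and no field. The first two results rest on two-replica identities that are special to the Ising model.

Here we replace \eqref{eq:old} by an asymptotic formula that is uniform in the field, the temperature and the direction (Theorem \ref{thm:main}). We prove it for all the planar Potts models with a continuous transition. We also obtain a uniform upper gap on the lattice (Theorem \ref{thm:gap}).

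As in the classical theory \cite{CIV08}, the asymptotics come from a renewal equation. For $q>2$ we have no representation of the truncated function as a connection probability, so we decompose observables instead of clusters. Section \ref{sec:mix} proves mixing at the right scale, and Section \ref{sec:rate} identifies its exact rate. Section \ref{sec:ren} derives the renewal equation, which is solved in Section \ref{sec:proof}.

\subsection{Main results}
The Potts model gives a colouring $\tau$ with values in $\{1,\dots,q\}$ the weight $\exp(\beta\sum_{u\sim v}1_{\tau_u=\tau_v}+h\sum_v1_{\tau_v=1})$. Put $p=1-e^{-\beta}$; the critical value is $p_c=\sqrt q/(1+\sqrt q)$. In infinite volume, let
\[G(x):=\Cov(1_{\tau_0=1},1_{\tau_x=1}).\]
Section \ref{sec:pre} extends this definition to real $q$. For $q=2$ and $h=2H$ one has $4G(x)=\langle\sigma_0;\sigma_x\rangle$.

Let $\pi_1(n)$ be the probability that $0$ is connected to the boundary of $\Lambda_n:=[-n,n]^2$ in critical FK percolation without field. We round $n$ down and put $\pi_1(0)=1$. Let $\xi=\xi(p)$ be the zero-field correlation length of the FK model, so that $\xi(p_c)=\infty$. Define
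\[\ell=\ell(h):=\inf\{n\in\mathbb N:hn^2\pi_1(n)\geq1\},\qquad L:=100\lceil\min\{\xi,\ell\}\rceil.\]
The factor $100$ is only a convenience. Fix any $\lambda\geq1$. We call $(p,h)\in[\frac1{10},\frac9{10}]\times[0,2]$, other than $(p_c,0)$, \emph{admissible} in each of the following cases:
\begin{itemize}
\item $p\geq p_c$ and $\ell\leq\lambda\xi$;
\item $p<p_c$ and $q=2$;
\item $p<p_c$, $q>2$ and $\ell/\xi\notin[1/\lambda_0,\lambda_0]$.
\end{itemize}
Here $\lambda_0=\lambda_0(q)$ is a constant chosen in Proposition \ref{prop:mix}. In particular, the half-lines $\{p=p_c,\,h>0\}$ and $\{p<p_c,\,h=0\}$ are admissible for every $q$. Constants $c,C\in(0,\infty)$, and those implied by $\asymp$ and $O(\cdot)$, depend only on $q$ and $\lambda$.

\begin{theorem}\label{thm:main}
Let $q\in[2,4]$. For each admissible $(p,h)$ there are a norm $\nu_{p,h}$ on $\mathbb R^2$ and a function $\Psi_{p,h}$ on the unit circle, with $\nu_{p,h}(x)\asymp|x|/L$ and $\Psi_{p,h}\asymp1$, such that for all $x\in\ZZ^2$ with $|x|\geq L$,
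\begin{equation}\label{eq:main}
G(x)=\Psi_{p,h}\Big(\frac x{|x|}\Big)\,\pi_1(L)^2\sqrt{\frac L{|x|}}\;e^{-\nu_{p,h}(x)}\bigg(1+O\Big(\sqrt{\frac L{|x|}}\Big)\bigg).
\end{equation}
The norm is analytic away from $0$. Moreover, for all $x\in\ZZ^2$,
\begin{equation}\label{eq:two}
G(x)\asymp\pi_1(|x|\wedge L)^2\,(1+|x|/L)^{-1/2}e^{-\nu_{p,h}(x)}.
\end{equation}
\end{theorem}

For $q=2$ one has $\pi_1(n)\asymp n^{-1/8}$ \cite{DHN11}. At $\beta_c$, \eqref{eq:two} then reads
\[\langle\sigma_0;\sigma_x\rangle\asymp H^{2/15}(H^{8/15}|x|)^{-1/2}e^{-\nu_{p_c,2H}(x)}\quad\text{for }|x|\geq H^{-8/15},\]
which contains \eqref{eq:old}. The mass $\tilde M$ is the supremum of those $m$ for which $G(x)e^{m|x|}$ is bounded. The next corollary is immediate.

\begin{corollary}
For admissible $(p,h)$ one has $\tilde M\asymp1/L$. If $\pi_1(n)=n^{-\alpha_1+o(1)}$, then $\tilde M=h^{1/(2-\alpha_1)+o(1)}$ at $p_c$ as $h\downarrow0$.
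\end{corollary}

For $q=4$ it is known that $\alpha_1=1/8$ \cite{C26}, so the mass exponent is $8/15$. For $q=3$ the value $\alpha_1=2/15$ corresponds to $15/28$. Our second result says that the mass is isolated, uniformly on the scale $1/L$.

\begin{theorem}\label{thm:gap}
Let $q\in[2,4]$. For each admissible $(p,h)$ there is $Z_{p,h}\asymp L\pi_1(L)^2$ such that for all integers $n\geq L$,
\[\sum_{y\in\ZZ}G((n,y))=Z_{p,h}\,e^{-n\nu_{p,h}((1,0))}\big(1+O(e^{-cn/L})\big).\]
\end{theorem}

\begin{remark}
At $h=0$ and $p<p_c$, $G$ is a multiple of the FK connectivity function. There \eqref{eq:main} sharpens the bounds of \cite{DM25} for $2\leq q<4$, and it covers the case $q=4$ excluded in that paper.
\end{remark}

\begin{remark}
Some condition like $\ell\leq\lambda\xi$ is necessary: for the Ising model with $p>p_c$ and $h=0$ the prefactor is $|x|^{-2}$ \cite{Wu66}. For $q>2$ we do not treat the band $p<p_c$, $\ell\asymp\xi$. The only missing input there is Proposition \ref{prop:mix}(ii). Our method does not reach $q<2$, where the proof of Lemma \ref{lem:fkg} breaks down.
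\end{remark}

\section{Preliminary definitions and results}\label{sec:pre}
\subsection{FK percolation with signs}
We refer to \cite{Gri06} for the FKG inequality, the domain Markov property and the comparison inequalities for FK percolation. Join every vertex to a ghost vertex $g$ by an \emph{external} edge. Let $\PP^\rho_{\Lambda,h}$ be the FK measure on $\Lambda$ with parameter $p$ on internal edges, parameter $1-e^{-h}$ on external edges, and boundary condition $\rho$. We write $\rho=\mathrm f$ for the free condition, and $\rho=\mathrm w$ when the boundary is wired to $g$.

Give the cluster of $g$ the sign $+$. Independently, give each other cluster the sign $+$ with probability $1/q$, and the sign $-$ otherwise. A \emph{site} is a vertex or the midpoint of an internal edge; a midpoint is adjacent to the two endpoints of its edge. Let $\sigma_v$ be the sign of the vertex $v$. Let $\sigma_e=0$ if $e$ is closed, and let $\sigma_e$ be the sign of its endpoints if $e$ is open. From now on clusters, paths and circuits use internal edges only, except in connections to $g$. Summing over external edges shows that $\sigma$ has weight
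\begin{equation}\label{eq:weight}
\Big(\frac p{1-p}\Big)^{\#\{e:\sigma_e\neq0\}}e^{h\#\{v:\sigma_v=+\}}(q-1)^{\#\{\text{minus clusters}\}}.
\end{equation}
Given $\sigma$, the external edges at plus vertices are open independently with probability $1-e^{-h}$, and the others are closed.

Let $\PP$ be the limit of $\PP^{\mathrm w}_{\Lambda_n,h}$. For admissible parameters it has no infinite minus cluster, and its conditional laws in finite sets are given by \eqref{eq:weight}. Put
\[s_x:=1_{\sigma_x=+}-1/q,\qquad G(x):=\Cov(s_0,s_x).\]
For integer $q$ this agrees with the earlier definition, by the Edwards--Sokal coupling.

For $A\subset\mathbb R^2$, let $\FF_A$ be generated by the values of $\sigma$ on the sites in $A$. Let $\osc_AF$ be the essential supremum minus the essential infimum of $\EE[F|\FF_A]$. For finite sets of sites $A,B$, put
\[\kk_{A,B}(\eta,\zeta):=\frac{\PP(\sigma_A=\eta,\sigma_B=\zeta)}{\PP(\sigma_A=\eta)\PP(\sigma_B=\zeta)}.\]
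We write $\Lambda_n(x)=x+\Lambda_n$, and $\mcon$ for connection by a minus path. Three consequences of the definitions will be used repeatedly.
\begin{enumerate}
\item[(P1)] Given an open circuit and its sign, the two sides are independent. Each has the same law as if $\sigma$ had that sign on the whole of the other side.
\item[(P2)] Given $\sigma$ outside a region, the one-edge conditional probabilities inside are at most those for the condition $\mathrm w$. So the edges are dominated by that measure, under any order of exploration.
\item[(P3)] Call $x$ \emph{armed} in a box around it if it is connected within the box to $g$ or to the boundary. If $x$ is not armed, then $s_x$ has conditional mean zero, given all edges and the signs outside the box.
\end{enumerate}

\subsection{Basic properties}
We order the values of $\sigma$ by $-<0<+$. Unless we speak of FK edges, ``increasing'' refers to this order. For vertex signs the next lemma is due to H\"aggstr\"om \cite{Hag99}.

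\begin{lemma}\label{lem:fkg}
For $q\geq2$ the weight \eqref{eq:weight} satisfies the FKG lattice condition, also when the field varies with the vertex.
\end{lemma}
\begin{proof}
The allowed configurations are closed under pointwise maximum and minimum. The number of minus clusters plus the number of plus vertices equals the number of components of the spanning subgraph formed by the minus edges. This is a supermodular function of that edge set, and $q-1\geq1$. All other factors depend on one site.
\end{proof}

The lattice condition is preserved by marginals, by conditioning on sites and by one-site weights \cite{KR80}. All the resulting measures are therefore positively associated, and they increase with the conditioning and with the field. In particular $\EE[F|\FF_A]$ is increasing when $F$ is, and $\log\kk_{A,B}$ is supermodular.

\begin{lemma}\label{lem:sub}
Let $\mu$ satisfy the lattice condition, let $F$ be increasing, and let $S,B$ be finite sets of coordinates. Then
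\[\big\|\mu[F|\FF_{S\cup B}]-\mu[F|\FF_S]\big\|_{L^1(\mu)}\leq2\big(\mu[F]-\mu[F\mid B\text{ is in its lowest state}]\big).\]
\end{lemma}
\begin{proof}
Let $F_*$ be the minimum of $\mu[F|\FF_{S\cup B}]$ over the states of $B$ compatible with the state of $S$. It lies below both conditional expectations, so the left side is at most $2(\mu[F]-\mu[F_*])$. The support of $\mu$ is a lattice, so $F_*$ is increasing. Hence $\mu[F_*]\geq\mu[F_*\mid B\text{ lowest}]=\mu[F\mid B\text{ lowest}]$.
\end{proof}

The next lemma collects the zero-field estimates that we need. See \cite{DST17}, and Theorems 1.3, 1.4, 2.1 and Propositions 2.2, 2.3, 2.13 of \cite{DCM22}.

\begin{lemma}[\cite{DST17,DCM22}]\label{lem:rsw}
Let $h=0$, $b\geq1$ and $n\leq b\xi$. The following RSW and one-arm bounds hold under any boundary condition on $\Lambda_{2n}$, with constants depending on $b$. Each rectangle in $\Lambda_n$ with sides at least $n/b$ has an open crossing in a given direction with probability at least $c$, and likewise a dual crossing. The probability of $0\leftrightarrow\partial\Lambda_n$ is comparable to $\pi_1(n)$.

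Moreover, there is $\alpha\in(0,1/2)$ such that
\begin{equation}\label{eq:arm}
\pi_1(m)\leq C\big(n/(m+1)\big)^\alpha\pi_1(n)\quad\text{for all }n\geq1,\ 0\le m\leq n.
\end{equation}
Finally, for $p<p_c$ and all $n$,
\begin{equation}\label{eq:subcr}
\PP^{\mathrm w}_{\Lambda_{2n},0}(\Lambda_n\leftrightarrow\partial\Lambda_{2n})\leq Ce^{-cn/\xi}.
\end{equation}
\end{lemma}

Sums of the following kind are familiar from moment bounds for the Ising field \cite{FM17}.

\begin{lemma}\label{lem:nn}
For vertices $x_1,\dots,x_k\in\Lambda_n$, let $d_i$ be the distance from $x_i$ to $\partial\Lambda_n\cup\{x_j:j\neq i\}$. Then
\[\sum_{x_1,\dots,x_k}\prod_i\pi_1(d_i)^2\leq\big(Cn^2\pi_1(n)^2\big)^kk!.\]
\end{lemma}
\begin{proof}
Take the $x_i$ independent and uniform. Put $b_i=(n/(\mathrm{dist}(x_i,\partial\Lambda_n)+1))^{2\alpha}$. Let $u_i$ be the maximum of $1$ and of $(n/(|x_i-x_j|+1))^{4\alpha}$ over $j<i$, and define $v_i$ in the same way with $j>i$. Then
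\[(n/(d_i+1))^{2\alpha}\leq b_i+\sqrt{u_iv_i}\leq\sqrt{(b_i+u_i)(b_i+v_i)}.\]
Since $\alpha<1/2$, the conditional mean of $b_i+u_i$ given $x_1,\dots,x_{i-1}$ is at most $Ci$. So $\prod_i(b_i+u_i)$ has mean at most $C^kk!$, and by symmetry so does $\prod_i(b_i+v_i)$. Now apply Cauchy--Schwarz and \eqref{eq:arm}.
\end{proof}

\section{Mixing at the scale $L$}\label{sec:mix}
\subsection{Scales below $L$}
Following \cite{CJN}, we compare with zero field through a Radon--Nikodym derivative. Lemma \ref{lem:nn} takes the place of the GHS inequality. For $x\in\Lambda_n$, let $\mathcal H_x$ be the event that the cluster of $x$ is minus, lies in $\Lambda_{3n}$, and contains a circuit around $\Lambda_n$.

\begin{lemma}\label{lem:win}
Suppose $n\leq b\xi$ and $hn^2\pi_1(n)\leq b$. For every $\rho$, with constants depending on $b$:
\begin{enumerate}
\item[(i)] the density $X$ of the law of $\sigma$ under $\PP^\rho_{\Lambda_n,h}$ with respect to $\PP^\rho_{\Lambda_n,0}$ satisfies $\EE^\rho_{\Lambda_n,0}[X^2+X^{-2}]\leq C$;
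\item[(ii)] $\PP^{\mathrm w}_{\Lambda_n,h}(0\leftrightarrow g)\leq C\pi_1(n)$;
\item[(iii)] $\sum_{x\in\Lambda_n}\PP^\rho_{\Lambda_{4n},h}(\mathcal H_x)\geq cn^2\pi_1(n)$ if $n\geq100$.
\end{enumerate}
For $p\leq p_c$, part (i) does not require $n\leq b\xi$.
\end{lemma}
\begin{proof}
Write $\EE_0$ for the zero-field expectation and $M=\sum_{x\in\Lambda_n}s_x$. Then $X=e^{hM}/\EE_0e^{hM}$, and the denominator is at least $1$ by Jensen's inequality. Applying (P3) in disjoint boxes of radii $d_i/3$ gives $|\EE_0\prod_is_{x_i}|\leq\prod_iC\pi_1(d_i)$. For $p\leq p_c$ this holds at every scale. Lemma \ref{lem:nn} and Cauchy--Schwarz yield
\[|\EE_0M^k|\leq(Cn^2\pi_1(n))^k\sqrt{k!},\]
and (i) follows.

Next, $(1-1/q)\sum_x\PP^{\mathrm w}_{\Lambda_n,h}(x\leftrightarrow g)=\EE_0[XM]\leq Cn^2\pi_1(n)$. Each probability in the sum is at least $\PP^{\mathrm w}_{\Lambda_{2n},h}(0\leftrightarrow g)$. Replacing $n$ by $n/2$ gives (ii).

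For (iii), work in $\Lambda_{4n}$ and let $V=\sum_{x\in\Lambda_n}1_{\mathcal H_x}$. At zero field, first place a dual circuit in $\Lambda_{3n}\setminus\Lambda_{2n}$. Inside it place an open circuit joined to $x$, and then choose the sign minus. This gives $\EE_0V\geq cn^2\pi_1(n)$. The one-arm bound gives $\EE_0V^2\leq Cn^4\pi_1(n)^2$. We conclude by H\"older's inequality:
\[\EE_0V\leq\EE_0[VX]^{1/2}\EE_0[V^2]^{1/4}\EE_0[X^{-2}]^{1/4}.\qedhere\]
\end{proof}

Let $n\leq bL$. By (i) and RSW, minus crossings at scale $n$ have $\PP$-probability at least $c$. By (iii) and translation invariance, a given vertex has a minus arm of length $n$ with probability at least $c\pi_1(n)$. These events are decreasing, so they can be combined by Lemma \ref{lem:fkg}; we call this \emph{gluing}. Conditioning on the FK edges and using their FKG inequality gives
\begin{equation}\label{eq:Gtau}
G(x)\geq q^{-1}\PP(0\mcon x).
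\end{equation}
Gluing gives the lower bound, and (P3) with (ii) the upper bound, in
\begin{equation}\label{eq:short}
G(x)\asymp\pi_1(|x|)^2\quad\text{for }|x|\leq bL,
\end{equation}
with constants depending on $b$.

\subsection{Scales above $L$}
We first show that the field creates plus circuits under free boundary conditions. We then show that a minus boundary does not penetrate.

\begin{lemma}\label{lem:free}
Let $p\leq p_c$ and $1000\ell\leq N\leq\xi$. Let $E$ be the event that an open circuit in $\Lambda_{2N}$ surrounds $\Lambda_N$ and is connected to $g$ within $\Lambda_{2N}$. Then $\PP^{\mathrm f}_{\Lambda_{3N},h}(E)\geq1-C(\ell/N)^c$.
\end{lemma}
\begin{proof}
Put $\psi_u=\PP^{\mathrm f}_{\Lambda_{3N},u}$, $n_0=\lfloor N/1000\rfloor$ and $h_0=1/(n_0^2\pi_1(n_0))$. By \eqref{eq:arm}, $h/h_0\geq cN/\ell$, so we may assume $h\geq h_0$. At zero field, the second moment method shows that with probability at least $c$ there are $cN^2\pi_1(N)$ vertices of $\Lambda_N$ joined to such a circuit. Each external edge is open with conditional probability at least $(1-e^{-h_0})/q$. Hence $\psi_{h_0}(E)\geq c$.

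Let $u\in[h_0,h]$. The derivative of $\psi_u(E)$ is $(1-e^{-u})^{-1}$ times the sum of the covariances of $1_E$ with the external edges. Given $\sigma$, these edges are independent and $E$ is increasing in them. Thus
\[\frac d{du}\psi_u(E)\geq\sum_x\Cov_{\psi_u}(1_E,s_x)=\sum_x\sum_{\CC\ni x}\psi_u(\CC\text{ is a minus cluster})\,\Delta(\CC).\]
Here $\Delta(\CC):=\psi_u(E)-\psi_u(E\mid\text{all edges touching }\CC\text{ are closed})\geq0$, and we used that $E$ does not depend on the edges of a minus cluster.

Put $n=100\ell(u)\leq N/10$, so that $un^2\pi_1(n)\asymp1$. Cover $\Lambda_{2N}$ by the boxes $B=\Lambda_n(y)$, $y\in n\ZZ^2\cap\Lambda_{2N}$. Suppose $\CC\subset\Lambda_{3n}(y)$ surrounds $B$. Once the edges touching $\CC$ are closed, the region it encloses is independent of the rest and cannot be used by $E$. So $\Delta(\CC)\geq\Delta(B)$. Lemma \ref{lem:win}(iii) now gives the first inequality in
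\[u\frac d{du}\psi_u(E)\geq c\sum_B\Delta(B)\geq c\,\psi_u(E)(1-\psi_u(E)).\]
The second is Lemma \ref{lem:sub} for the FK edges, with the boxes revealed one at a time. Integrate from $h_0$ to $h$.
\end{proof}

\begin{lemma}\label{lem:minus}
Suppose $\ell\leq\lambda\xi$ and $N\geq10L$. Condition on $\sigma\equiv-$ on $\partial\Lambda_{8N}$. Then the minus cluster $\CC$ of the boundary meets $\Lambda_{4N}$ with probability at most $CL/N$.
\end{lemma}
\begin{proof}
Let $S_1=\Lambda_{7N}$ and $S_2=\Lambda_{5N}$. Let $\mu_0$ be the conditioned measure on $\Lambda_{8N}$ with no field. Obtain $\mu_i$ from $\mu_{i-1}$ by adding the field $h/2$ on $S_i$. By monotonicity it suffices to treat $\mu_2$.

Given $\CC$, the rest of the box has free boundary conditions. A vertex $x$ there is plus with probability $1/q$ plus $(1-1/q)$ times the probability of $x\leftrightarrow g$. The latter probability decreases as $\CC$ grows. Integrating over the added field shows that the law of $\CC$ under $\mu_i$ has density proportional to $e^{-V_i}Y_i$ with respect to $\mu_{i-1}$. Here $V_i=h|\CC\cap S_i|/(2q)$, and $Y_i$ is a decreasing function of $\CC$. By positive association,
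\[\mu_i[e^{V_i}]=\frac{\mu_{i-1}[Y_i]}{\mu_{i-1}[Y_ie^{-V_i}]}\leq\frac1{\mu_{i-1}(V_i=0)}.\]
For $y\in L\ZZ^2$ with $\Lambda_L(y)\subset S_i$, let $\vartheta_i(y)=\mu_i(\CC\text{ meets }\Lambda_L(y))$. Since $\mu_i$ is dominated by $\PP$, gluing gives $\mu_i(x\in\CC)\geq c\pi_1(L)\vartheta_i(y)$ for $x\in\Lambda_L(y)$. As $hL^2\pi_1(L)\geq c$, Jensen's inequality yields
\[\sum_y\vartheta_i(y)\leq-C\log\mu_{i-1}(V_i=0).\]
By RSW at scale $L$, we have $\mu_0(V_1=0)\geq e^{-CN/L}$ and $\vartheta_1\leq1-c$. So $\sum\vartheta_1\leq C$ along one of the square contours of boxes between $S_2$ and $\partial S_1$. Positive association then gives $\mu_1(V_2=0)\geq c$, and hence $\sum_y\vartheta_2(y)\leq C$. If $\CC$ reaches $\Lambda_{4N}$, it meets at least $cN/L$ boxes in $S_2$. Markov's inequality completes the proof.
\end{proof}

\begin{proposition}\label{prop:mix}
If $\lambda_0$ is large enough, the following hold for admissible $(p,h)$.
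\begin{enumerate}
\item[(i)] $\PP(\Lambda_{nL}\mcon\partial\Lambda_{2nL}\mid\FF_{\Lambda_{3nL}^c})\leq Ce^{-cn}$.
\item[(ii)] Let $A\subset D$ be convex, with $\mathrm{diam}\,D\leq RL$ and $\mathrm{dist}(A,D^c)\geq nL$, where $R\geq2$ and $n\geq C\log R$. Then $|\kk_{A,B}-1|\leq e^{-cn}$ for all finite $B\subset D^c$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (ii), enlarge $A$ and $B$ slightly so that they contain two circuits bounding the ring between them. Let
\[\Theta:=\frac{\kk(+,+)\kk(-,-)}{\kk(+,-)\kk(-,+)},\]
where $\pm$ denote constant configurations. By supermodularity, every cross-ratio of $\kk$ lies in $[\Theta^{-2},\Theta^2]$. Averaging shows that $\kk$ does too. So it suffices to prove $\Theta\leq1+C\epsilon$, where $\epsilon=R^Ce^{-cn}$.

\emph{Case 1: $p\geq p_c$ or $\ell<\xi/\lambda_0$.} Use Lemma \ref{lem:minus}, and then Lemma \ref{lem:free} at the parameter $\min\{p,p_c\}$. For $N=N_0L$, a plus circuit surrounds $\Lambda_N$ in $\Lambda_{2N}$ with probability as close to $1$ as we wish, whatever $\sigma$ is outside $\Lambda_{9N}$. For $p<p_c$ the constant $N_0$ depends only on $q$, and we take $\lambda_0\geq100N_0$. A Peierls argument now gives (i). It also shows that the ring contains a separating plus circuit with conditional probability at least $1-\epsilon$, given $\sigma_A$ and $\sigma_B$. Conditioning on the outermost such circuit and using (P1), we get
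\begin{align*}
\PP(\sigma_A\equiv+\mid\sigma_B\equiv-)&\geq(1-\epsilon)\PP(\sigma_A\equiv+\mid\sigma_B\equiv+),\\
\PP(\sigma_A\equiv-\mid\sigma_B\equiv+)&\geq(1-\epsilon)\PP(\sigma_A\equiv-\mid\sigma_B\equiv-).
\end{align*}
Thus $\Theta\leq(1-\epsilon)^{-2}$.

In the other cases $p<p_c$ and $L\asymp\xi$. Then (i) follows from \eqref{eq:subcr}, after removing the field and making the boundary minus.

\emph{Case 2: $p<p_c$ and $\ell>\lambda_0\xi$.} By \eqref{eq:subcr} and Lemma \ref{lem:win}(i), $\PP^{\mathrm w}_{\Lambda_{2N},h}(\Lambda_N\leftrightarrow\partial\Lambda_{2N})\leq Ce^{-cN/\xi}$ for $2N<\ell$. If $\lambda_0$ is large, a Peierls argument applies. So under the condition $(+,+)$, each third of the ring contains a separating dual circuit with probability at least $1-\epsilon$. Use (P2) and explore the boundary clusters of the dominating configuration. This shows that the four laws $\mu^{\pm\pm}$ of $\sigma$ on the middle third are within $C\epsilon$ of each other in total variation.

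We finish as in \cite{Ale98}. If a configuration $\eta$ of the middle third contains a separating dual circuit, then \eqref{eq:weight} factorizes, and $\Theta=\mu^{+-}(\eta)\mu^{-+}(\eta)/(\mu^{++}(\eta)\mu^{--}(\eta))$. By Markov's inequality, these four probabilities agree up to factors $1+O(\epsilon)$ for some such $\eta$.

\emph{Case 3: $q=2$, $p<p_c$ and $\ell\geq\xi/\lambda_0$.} Contract $A$ and $B$ to vertices $u$ and $v$. Adding fields at $u$ and $v$ does not change $\Theta$. Choose them so that the law of $(\sigma_u,\sigma_v)$ is invariant under a global flip. Then $\Cov(\sigma_u,\sigma_v)=\tanh(\frac14\log\Theta)$. For an Ising ferromagnet with arbitrary real fields, the covariance of two spins is at most its value in zero field \cite[Corollary 1.3]{DSS23}. That value is the probability that the ring is crossed, which is at most $\epsilon$ by \eqref{eq:subcr}.
\end{proof}

\section{The exact rate of mixing}\label{sec:rate}
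From now on we rescale the lattice to $a\ZZ^2$ with $a=1/L$, and put $\bar\pi=\pi_1(L)$. All boxes and distances are in the new units. Let $\mathcal A_x$ be the event that $x$ is armed in $\Lambda_1(x)$. We use two substitutes for the normalized spin:
\[r_x:=\big(\EE[s_x1_{\mathcal A_x}|\sigma]-\EE s_x\big)/\bar\pi,\qquad\bar s_x:=\EE[s_x|\FF_{\Lambda_1(x)^c}]/\bar\pi.\]
By (P2), (P3) and Lemma \ref{lem:win}(ii), $\|r_x\|_1\leq C$ and $\|\bar s_x\|_\infty\leq C$. The function $r_x$ is $\FF_{\Lambda_1(x)}$-measurable and has mean zero. If $F$ does not depend on the sites of $\Lambda_1(x)$, then
\[u_F(x):=\Cov(F,s_x)/\bar\pi=\EE[r_xF].\]
Put $\Gamma(x):=\EE[r_0\bar s_x]$. It is bounded, and it equals $G(Lx)/\bar\pi^2$ for $|x|>3$.

\subsection{Two correlation inequalities}
The first is a Harnack inequality.

\begin{lemma}\label{lem:har}
If $F$ is bounded, increasing and does not depend on $\Lambda_8(z)$, then $u_F(z)\asymp\osc_{\Lambda_5(z)}F$.
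\end{lemma}
\begin{proof}
Take $z=0$. The upper bound on $u_F$ follows from $\|r_0\|_1\leq C$. For the lower bound we reveal, one at a time, whether certain edges are open. Let $\mathcal P$ be the graph formed by $0$ and the revealed open edges. Let $\mathcal D$ consist of the faces in $\Lambda_5$ and those joined to them across revealed closed edges. As long as possible, reveal an edge of $\Lambda_7$ that has an endpoint in $\mathcal P$ and borders a face of $\mathcal D$.

Given the history and $\sigma_0=\pm$, let $F^\pm$ be the conditional mean of $F$, and let $p^\pm$ be the probability that the next edge is open. The probability of $\sigma_0=+$ given all FK edges is increasing in those edges, so $p^+\geq p^-$. When $\sigma_0=+$, the next edge has value $+$ if it is open and $0$ otherwise. By Lemma \ref{lem:fkg}, $F^+$ is larger in the first case. Therefore $F^+-F^-$ is a supermartingale under $\PP(\,\cdot\mid\sigma_0=-)$. It is nonnegative, again by Lemma \ref{lem:fkg}.

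Suppose that $0$ is joined to an open circuit in $\Lambda_6$ around $\Lambda_5$. We claim that the final graph $\mathcal P$ encloses every face of $\Lambda_5$. Note that $\mathcal D$ stays inside the circuit. If the claim fails, some face of $\Lambda_5$ touches $\mathcal P$ from its unbounded side. Walk around the outer boundary of $\mathcal P$, starting in that face. Each edge crossed on the way touches $\mathcal P$ and borders a face of $\mathcal D$. So it was revealed closed, and the next face also lies in $\mathcal D$. Thus the cluster of $0$ does not enter the unbounded side of $\mathcal P$, which is a contradiction.

So $\mathcal P$ contains a circuit enclosing $\Lambda_5$. Since $\mathcal D$ cannot cross it, no edge outside it was revealed. By (P1) and monotonicity, the final value of $F^+-F^-$ is at least $\osc_{\Lambda_5}F$. Hence
\[\Cov(F,s_0)\geq\PP(\sigma_0=+)\,\PP(\sigma_0=-,\ 0\text{ is joined to such a circuit})\,\osc_{\Lambda_5}F.\]
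The first factor is at least $1/q$, and the second is at least $c\bar\pi$ by gluing.
\end{proof}

The second inequality is in the spirit of Talagrand's bound for product measures \cite{Tal96}.

\begin{proposition}\label{prop:relay}
If $f$ and $F$ are bounded, increasing and do not depend on $\Lambda_9(z)$, then $\Cov(f,F)\geq c\,u_f(z)u_F(z)$.
\end{proposition}
\begin{proof}
Take $z=0$. We may assume that $f$ and $F$ have mean zero and that $\osc_{\Lambda_4}f=\osc_{\Lambda_4}F=1$. By Lemma \ref{lem:har}, $u_f\asymp u_F\asymp1$ on $\Lambda_1$. Let $\epsilon=\theta/(L\bar\pi)$, where $\theta$ is a small constant; note that $L\bar\pi\geq c$. Given $\sigma$, take independent variables $Y_x=\pm1$ with means $\epsilon s_x$, one for each vertex of $\Lambda_1$. Conditioning on $Y$ introduces only one-site weights. By positive association,
\[\Cov(f,F)\geq\Cov(\EE[f|Y],\EE[F|Y])=\mathsf E[T_fT_F/T_1].\]
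Here $\mathsf E$ averages over uniform signs $Y$, and $T_f(Y):=\EE[f\prod_x(1+\epsilon s_xY_x)]$ with $Y$ fixed.

By (P3) and Lemma \ref{lem:win}(ii), $|\EE[f\prod_{x\in S}s_x]|\leq\prod_{x\in S}C\pi_1(d_x)$, with $d_x$ as in Lemma \ref{lem:nn} in lattice units. Indeed, after inserting the events that the points are armed, we can replace $f$ by $\EE[f|\FF_{\Lambda_4}]$. The same bound holds for $F$ and for $1$. So by Lemma \ref{lem:nn}, the parts of degree $k$ in $Y$ of $T_f$, $T_F$ and $T_1$ have $L^2$ norm at most $(C\theta)^k$. Consequently
\[\mathsf E[T_fT_F]=\epsilon^2\bar\pi^2\sum_xu_f(x)u_F(x)+O(\theta^4)\geq c\theta^2.\]
It remains to bound $\mathsf E[T_f(1-T_1)X]$, where $X=T_F/T_1$. We have $|X|\leq1$. Also $X=T_F+X(1-T_1)$, so $\|X\|_2\leq C\theta$. Each of $T_f$ and $1-T_1$ is a linear part with $L^4$ norm $O(\theta)$, by Khintchine's inequality, plus a remainder with $L^2$ norm $O(\theta^2)$. So this term is $O(\theta^3)$.
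\end{proof}

It follows that $\Gamma(x+y)\geq c\Gamma(x)\Gamma(y)$ when $x$, $y$ and $x+y$ have length at least $20$. Gluing and \eqref{eq:Gtau} give $\Gamma(x)\geq e^{-C|x|}$ for $|x|>3$. For such $x$ we have $\Gamma(x)=\EE[r_0r_x]$, so Proposition \ref{prop:mix}(ii) gives $\Gamma(x)\leq Ce^{-c|x|}$. By Fekete's lemma, $\nu(x):=-\lim_jj^{-1}\log\Gamma(jx)$ exists and extends to a norm, with
\begin{equation}\label{eq:norm}
\nu(x)\asymp|x|,\qquad|\Gamma(x)|\leq Ce^{-\nu(x)},\qquad\PP(\Lambda_1\mcon\Lambda_1(x))\leq Ce^{-\nu(x)}.
\end{equation}
The last bound follows from the second by gluing at both ends and \eqref{eq:Gtau}.

\subsection{An approximate Markov property}
A \emph{domain of size at most $R$} is a convex set of diameter at most $R$, or the complement of one. We always take $R\geq2$, so that $R^C$ absorbs constants. Write $\nu(x,A)$ for the $\nu$-distance to $A$, and put $A^n:=\{x:\nu(x,A)\leq n\}$.

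A \emph{crossing} of the ring $A^n\setminus A$ is a component of its minus sites that is adjacent to both sides. Let $\WW(A,n)$ be the event that there are at least two crossings; for $n\leq C$ let it be the sure event. By \eqref{eq:weight}, \emph{off $\WW(A,n)$ the two sides are conditionally independent given the ring}. The next lemma shows that this exceptional event decays strictly faster than $\Gamma$. As in \cite{MOS94}, the point is that a one-dimensional defect cannot carry a long connection.

\begin{lemma}\label{lem:wire}
There is a constant $\delta\in(0,1/10)$ such that $\PP(\WW(A,n))\leq R^Ce^{-(1+4\delta)n}$ for every domain $A$ of size at most $R$.
\end{lemma}
\begin{proof}
By \eqref{eq:norm}, a crossing exists with probability at most $(R+n)^Ce^{-n}$. Consider the blocks $\Lambda_M(z)$, $z\in M\ZZ^2$, where $M$ is a large constant and $n\geq CM$. For a crossing $\CC$, let $Z$ be the set of blocks for which $\Lambda_{4M}(z)$ meets $\CC$. Call $\CC$ \emph{thin} if $|Z|\leq C_1n/M$. By Proposition \ref{prop:mix}(i) and a Peierls argument at a fixed scale, each crossing meets at most $Cn$ unit boxes, except with probability $(R+n)^Ce^{-2n}$. Since crossings are connected, they are then all thin, with $C_1$ independent of $M$.

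Order the crossings by their first sites in some enumeration. Fix a thin $\CC$, and let $\mu$ be $\PP$ conditioned on $\CC$ being a crossing. This fixes the values of some sites, so $\mu$ is positively associated. Under $\mu$, the event that $\CC$ is first is increasing, and the event $E$ that there is another crossing is decreasing. They are thus negatively correlated. Summing over $\CC$, we see that it suffices to prove $\mu(E)\leq(R+n)^Ce^{-cn}$.

Call a block \emph{bad} if a minus path disjoint from $\CC$ joins it to $\partial\Lambda_{2M}(z)$. Condition on the sites outside $\Lambda_{3M}(z)$. A block outside $Z$ is then bad with probability at most $Ce^{-cM}$. A block of $Z$ with $\Lambda_{4M}(z)$ inside the ring is good with probability at least $c_M>0$. To see this, make the boundary minus and remove the field. The edges then follow a wired FK measure on a subgraph of the box, and RSW provides a dual circuit.

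Choose $N\geq cn/M$ of the curves $\partial A^j$, with $n/3\leq j\leq2n/3$, at mutual distance at least $30M$. Let $\mathcal B$ be the set of bad blocks outside $Z$ that are joined to $Z$ by chains of such blocks. There are at most $C^{|Z|+k}$ choices of $\mathcal B$ with $k$ elements. So for large $M$, except with probability $(R+n)^Ce^{-cn}$, we have $|\mathcal B|<N/10$, and no chain of $N/10$ bad blocks outside $Z$ meets the ring. In that case a second crossing can meet only bad blocks of $Z\cup\mathcal B$.

Fix $\mathcal B$ with $|\mathcal B|<N/10$, and fix the sites in the boxes $\Lambda_{2M}(z)$ of its blocks. What remains of the conditioning is an increasing event. At least $N/3$ of the curves meet at most $C$ blocks of $Z$ and stay at distance $10M$ from $\mathcal B$. By positive association, one of these curves has all its $Z$-blocks good, except with probability $(1-c_M^C)^{N/3}$. Such a curve stops a second crossing.
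\end{proof}

\begin{lemma}\label{lem:infl}
Let $A$ be a domain of size at most $R$. Suppose that $F$ is bounded and increasing, does not depend on $A^K$, and has $\osc_{A^K}F\leq1$. Then
\[\osc_AF\leq R^C\Big(e^{-(1+\delta)K}+\sum_ze^{-(1+\delta)\nu(z,A)}u_F(z)\Big),\]
where the sum is over $z\in\ZZ^2\setminus A$ with $\Lambda_9(z)\subset A^K$.
\end{lemma}
\begin{proof}
Put $U(n)=\osc_{A^n}F$, $m_0=C\log(R+n)$ and $m=C_1m_0$. Suppose $n+2m\leq K$. Let $S=A^{n+m}\setminus A^{n+m_0}$, and let $\WW$ be the event that $S$ has two crossings. Off $\WW$ we have $\EE[F|\FF_{A^{n+m}}]=\EE[F|\FF_S]$. By Proposition \ref{prop:mix}(ii), conditioning on $\FF_{A^n}$ multiplies probabilities on $\FF_S$ by at most $2$. Hence
\[U(n)\leq4\|\EE[F|\FF_S]-\EE F\|_1+4\PP(\WW)U(n+m).\]
By Lemmas \ref{lem:sub} and \ref{lem:har}, the first term is at most $C\sum u_F(z)$, summed over the $z\in\ZZ^2$ for which $\Lambda_1(z)$ meets $S$. By Lemma \ref{lem:wire}, $4\PP(\WW)\leq e^{-(1+2\delta)m}$ if $C_1$ is large. Multiply by $e^{-(1+2\delta)n}$, and iterate from $n=0$ until $n+2m>K$. Finally use $e^{Cm}e^{-\delta n}\leq R^C$.
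\end{proof}

Taking $F=s_x/\bar\pi$ and using \eqref{eq:norm}, we get for every convex $A$ of size at most $R$ and every $x$,
\begin{equation}\label{eq:spin}
\osc_A\bar s_x\leq R^C\Big(e^{-(1+\delta)\nu(x,A)}+\sum_{z\in\ZZ^2}e^{-(1+\delta)\nu(z,A)}|\Gamma(x-z)|\Big)\leq R^Ce^{-\nu(x,A)}.
\end{equation}

\begin{proposition}\label{prop:sharp}
Let $A$ and $D$ be convex of size at most $R$, with $A^K\subset D$ and $K\geq C\log R$. Then $|\kk_{A,B}-1|\leq R^Ce^{-K}$ for all finite $B\subset D^c$.
\end{proposition}
\begin{proof}
Let $F=\pm1_{\sigma_A\equiv\pm}/\PP(\sigma_A\equiv\pm)$. By Proposition \ref{prop:mix}(ii), Lemma \ref{lem:infl} applies to $F$ and the domain $D^c$, with $K-C\log R$ in place of $K$. By \eqref{eq:spin}, $u_F(z)\leq R^Ce^{-\nu(z,A)}$. Since $\nu(z,A)+\nu(z,D^c)\geq K$, the bound follows for $\kk(\pm,\zeta)$. The ratio $\kk(\eta,\zeta)/\kk(\eta,-)$ is increasing in $\eta$, so it is $1+O(R^Ce^{-K})$ for all $\eta$. Averaging over $\zeta$ gives the same estimate for $\kk(\eta,-)$.
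\end{proof}

We also need mixing when an arbitrary set of sites is conditioned on.

\begin{lemma}\label{lem:screen}
Let $X$ be convex, let $D=X^W$ have size at most $R$, and let $W\geq C\log R$. Let $S,S'$ be finite sets of sites outside $X$ with $S\cap D=S'\cap D$. Then the expected total variation distance between the laws of $\sigma_X$ given $\FF_S$ and given $\FF_{S'}$ is at most $Ce^{-cW}$.
\end{lemma}
\begin{proof}
Let $S_0=S\cap D$, and let $S_1$ be its part within distance $2a$ of $D^c$. Let $\mu$ be the law given $\sigma$ on $D^c\cup S_1$. Let $\mu^+$ be the law given the same values on $S_1$ and the highest compatible values on $D^c$. The hard constraints have range $a$, so $\mu$ has a density $T$ with respect to $\mu^+$ on $\FF_{S_0\cup X}$. By Lemma \ref{lem:fkg}, $T$ is decreasing. By Proposition \ref{prop:mix}(ii), $\mu^+[T|\FF_X]=1+O(e^{-cW})$. So Lemma \ref{lem:sub} gives
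\[\big\|T-\mu^+[T|\FF_{S_0}]\big\|_{L^1(\mu^+)}\leq Ce^{-cW}.\]
The left side is twice the $\mu$-mean of the distance between the laws of $\sigma_X$ under $\mu(\cdot|\FF_{S_0})$ and $\mu^+(\cdot|\FF_{S_0})$. The second law depends only on $\sigma_{S_0}$. By averaging, both laws in the statement are close to it.
\end{proof}

\section{A renewal equation}\label{sec:ren}
\subsection{Sources and their value}
Let $\mathcal K=\{t:t\cdot x\leq\nu(x)\text{ for all }x\}$, and fix $t\in\partial\mathcal K$. All estimates are uniform in $t$. For bounded convex $A$, put $\fr A=\sup_At\cdot x$ and $\rad A=\sup_A|x|$. Note that $\fr A^n=\fr A+n$. In this section the \emph{size} of $A$ is the sum of its widths in the directions $t$ and $t^\perp$, which is comparable to its diameter.

A \emph{source on $A$} is an $\FF_A$-measurable function $f$ with mean zero; the set $A$ is part of the data. It is \emph{positive} if $\EE[fF]\geq0$ for all bounded increasing $F$ that do not depend on $A$. For example, $r_0$ is a positive source on $\Lambda_1$. Define
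\[\|f\|:=e^{\fr A}\|f\|_1,\qquad\|f\|_*:=e^{\fr A}\|f\|_\infty,\qquad\varphi_f(x):=\EE[f\bar s_x].\]
If $A$ has size at most $R$, then \eqref{eq:spin} gives
\begin{equation}\label{eq:phi}
|\varphi_f(x)|e^{t\cdot x}\leq R^C\|f\|.
\end{equation}
Our aim is to write $\Gamma=\varphi_{r_0}$ as a combination of its own translates.

We first construct a conserved quantity, by a device of Patterson \cite{Pat76}. For small $\epsilon>0$, let
\[w_\epsilon(x)=\exp\big(t\cdot x+\epsilon\min\{|x|,2T-|x|\}\big),\qquad Z_\epsilon=\sum_xw_\epsilon(x)|\Gamma(x)|.\]
Since $t\in\partial\mathcal K$, the sum is finite and tends to infinity with $T$. Choose $T=T(\epsilon)$ so that $Z_\epsilon\geq L^2/\epsilon$. Let $\VV(\varphi)$ be the limit of $Z_\epsilon^{-1}\sum_xw_\epsilon(x)\varphi(x)$ along an ultrafilter as $\epsilon\downarrow0$. The \emph{value} of a source is $\VV(f):=\VV(\varphi_f)$. By \eqref{eq:spin}, the averages defining it are bounded by $R^Ce^{\epsilon\rad A}\|f\|$. This justifies passing to the limit in the series below, and gives
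\begin{equation}\label{eq:val}
|\VV(f)|\leq R^C\|f\|,\qquad\VV(r_z)=e^{t\cdot z},\qquad\VV(f)\geq0\ \text{ for positive }f.
\end{equation}
Here we used that $\log w_\epsilon(x)-t\cdot x$ is $\epsilon$-Lipschitz, and that $\varphi_f\geq0$ off a bounded set when $f$ is positive. Let $\bar r_z$ be the average of $e^{-t\cdot y}r_y$ over the vertices $y\in\Lambda_1(z)$, so that $\VV(\bar r_z)=1$.

For a source $f$ on $A$, we write $f\simeq_K\sum_if_i$ if
\begin{equation}\label{eq:contact}
\Big|\varphi_f(x)-\sum_i\varphi_{f_i}(x)\Big|\leq e^{CK}\|f\|\,e^{-t\cdot x-\delta\nu(x,A)}\quad\text{for all }x.
\end{equation}
Then both sides have the same value. We write $\mathrm{Err}(b)$ for a sum of sources arranged in finite groups $k=0,1,\dots$, where group $k$ lives on subsets of $A^{CK+k}$ and has total norm at most $be^{-\delta k}$. If $K\leq R$, its value is $O(R^Cb)$.

\subsection{Four operations on sources}
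In this subsection $f$ is a source on a set $A$ of size at most $R$, with $R$ large and $R^{1/4}\leq K\leq R$. The first lemma needs only $K\geq C\log R$ as a lower bound.

\begin{lemma}[Moving]\label{lem:move}
Let $D$ be convex, with $A^K\subset D\subset A^{3K}$ and $\fr D=\fr A+K$. Put $\hat f=\EE[f|\FF_{D^c}]$ and $I=e^{\fr D}\|\hat f\|_\infty$. Let $\hat f_N=\EE[f|\FF_{D^N\setminus D}]$, a source on $D^N$. Then $I\leq R^C\|f\|$, and for $0\leq N\leq K$,
\[f\simeq_K\hat f_N+\mathrm{Err}(R^Ce^{-4\delta N}I).\]
In particular $|\VV(f)|\leq R^CI$.
\end{lemma}
\begin{proof}
The bound on $I$ is Proposition \ref{prop:sharp}. Off $\WW(D,k)$ we have $\hat f=\hat f_k$. Thus $\|\hat f_{k+1}-\hat f_k\|_1\leq2\|\hat f\|_\infty\PP(\WW(D,k))$. By Lemma \ref{lem:wire}, these differences for $k\geq N$ form an error of the stated order.

It remains to bound $\EE[(f-\hat f)\bar s_x]$. Consider the ring of width $\nu(x,D)-C$ around $\Lambda_1(x)$, which lies in $D^c$. The conditional mean of $\bar s_x$ given this ring is orthogonal to $f-\hat f$. It equals $\bar s_x$ unless the ring has two crossings. Also $\EE[\,|f|\,|\FF_{D^c}]\leq2\|f\|_1$. Hence $|\EE[(f-\hat f)\bar s_x]|\leq C\|f\|_1e^{-(1+\delta)\nu(x,D)}$, a bound that is trivial for $x$ near $D$. This implies \eqref{eq:contact}. For the last assertion take $N=0$.
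\end{proof}

\begin{lemma}[Smoothing]\label{lem:smooth}
If $f$ is positive, there is an increasing source $f'$ on $A^{2K}$ with $\|f'\|_\infty\leq\|f\|_1$ and $f\simeq_Kf'+\mathrm{Err}(e^{-cK}\|f\|)$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:move} with $N=\delta K/2$ and $D=A^N$. Up to an acceptable error, this replaces $f$ by a source $f_1$ on $A_1=A^{\delta K}$ with $\|f_1\|_1\leq\|f\|_1$. Now $\EE[f_1F]=\EE[f\,\EE[F|\FF_{D^N\setminus D}]]\geq0$ for \emph{all} increasing $F$.

Apply Lemma \ref{lem:move} to $f_1$ with $D=A^K$ and $N=K/2$. The error has order $R^Ce^{-\delta K}\|f\|$. With $B=D^N\setminus D$, the main term is the function $\zeta\mapsto\EE[f_1\kk_{A_1,B}(\cdot,\zeta)]$. Let $f'$ be the function $\zeta\mapsto\EE[f_1\log\kk_{A_1,B}(\cdot,\zeta)]$ minus its mean. It is increasing, because $\log\kk$ is supermodular. By Proposition \ref{prop:sharp}, it differs from the main term by at most $R^Ce^{-2(1-\delta)K}\|f\|_1$. As a source on $A^{3K/2}$, the difference has norm at most $e^{-cK}\|f\|$.
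\end{proof}

\begin{lemma}[Cutting]\label{lem:cut}
Cut $A$ by parallel lines at spacing $K^2$ into consecutive slices $X_1,X_2,\dots$, and put $X_0=\emptyset$. Let $f_j=\EE[f|\FF_{X_{j-1}\cup X_j}]-\EE[f|\FF_{X_{j-1}}]$, a source on $X_{j-1}\cup X_j$. Then
\[f\simeq_K\sum_jf_j+\mathrm{Err}(e^{-\delta K}\|f\|_*).\]
If $f$ is increasing, then each $f_j$ is positive.
\end{lemma}
\begin{proof}
The last assertion is positive association given $\FF_{X_{j-1}}$. Let $D=A^K$ and $B=D^{K/2}\setminus D$. Put $\kk_j=\kk_{X_{j-1}\cup X_j,B}$ and $\kk_j'=\kk_{X_{j-1},B}$. By Proposition \ref{prop:sharp},
\[\tilde\kk:=\prod_j\kk_j/\kk'_j=1+\sum_j(\kk_j-\kk_j')+O(R^Ce^{-2K}).\]
Sample the slices in order, each given only the previous one, and call the resulting law $\tilde\PP(\eta)$. If we also condition on $\sigma_B=\zeta$ at each step, we obtain the law $\tilde\PP(\eta)\tilde\kk(\eta,\zeta)$. Apply Lemma \ref{lem:screen} at each step, with $W=cK^2$. It shows that $\tilde\PP$ is within $R^Ce^{-cK^2}$ of the law of $\sigma_A$. Likewise $\tilde\PP(\eta)\tilde\kk(\eta,\zeta)\PP(\zeta)$ is within $R^Ce^{-cK^2}$ of the law of $(\sigma_A,\sigma_B)$. Therefore
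\[\sum_{\eta,\zeta}\PP(\eta)\PP(\zeta)\,|\kk_{A,B}-\tilde\kk|\leq R^Ce^{-cK^2}.\]
The source $f'=f-\sum_jf_j$ on $A$ satisfies
\[\EE[f'|\sigma_B=\zeta]=\EE\Big[f\Big(\kk_{A,B}-1-\sum_j(\kk_j-\kk'_j)\Big)(\cdot,\zeta)\Big].\]
So $\EE[f'|\FF_B]$ has $L^1$ norm at most $R^Ce^{-2K}\|f\|_\infty$. As a source on $A^{3K/2}$, it has norm at most $R^Ce^{-K/2}\|f\|_*$. Now apply Lemma \ref{lem:move} to $f'$ with $N=K/2$.
\end{proof}

\begin{lemma}[Extracting a spin]\label{lem:peel}
Let $f$ be increasing, or let $f=r_0$. Let $D=A^{3K}\cap\{t\cdot x\leq\fr A+K\}$, and let $I$ be as in Lemma \ref{lem:move}. There is $z\in D\cap\ZZ^2$ with $t\cdot z\geq\fr A+K/2$ such that, for $v=c\,e^{t\cdot z}u_f(z)$, the source $f-v\bar r_z$ on $A^{4K}$ is positive and
\[0\leq v\leq\VV(f)\leq R^CI,\qquad I\leq R^C\big(v+e^{-\delta K/2}\|f\|\big).\]
\end{lemma}
\begin{proof}
If $f=r_0$, it can be replaced by the increasing function $(s_0-\EE s_0)/\bar\pi$ in all covariances and conditional means below. Put $d(z)=\nu(z,D^c)$. Proposition \ref{prop:mix}(ii) and Lemma \ref{lem:infl} give
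\[\|\hat f\|_\infty\leq R^C\Big(e^{-(1+\delta)K}\|f\|_1+\sum_ze^{-(1+\delta)d(z)}u_f(z)\Big),\]
with at most $R^C$ terms in the sum. By \eqref{eq:spin}, $u_f(z)\leq R^Ce^{-\nu(z,A)}\|f\|_1$. Also $\nu(z,A)+d(z)\geq K$. So the terms with $d(z)\geq K/2$ or $\nu(z,A)\geq2K$ contribute at most $R^Ce^{-K-\delta K/2}\|f\|_1$. For the other terms, $d(z)=\fr D-t\cdot z<K/2$. Choose among them the $z$ that maximizes $e^{t\cdot z}u_f(z)$. This gives the bound on $I$.

Let $F$ be increasing and not depend on $A^{4K}$. Lemma \ref{lem:har} gives $\EE[\bar r_zF]\leq Ce^{-t\cdot z}u_F(z)$. So $\EE[(f-v\bar r_z)F]\geq0$ by Proposition \ref{prop:relay}, if $c$ is small. Then $v\leq\VV(f)$ by \eqref{eq:val}.
\end{proof}

\subsection{Iteration}
The norm of a source may grow under these operations, but its value is conserved. We therefore measure a positive source by
\[m_R(f):=\VV(f)+e^{-C_0R^{1/3}}\|f\|,\qquad C_0:=100/\delta.\]

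\begin{proposition}\label{prop:step}
Let $R$ be large, $n=R^{1/3}$, and let $f$ be a positive source on a set $A$ of size at most $R$. Put $m=m_R(f)$. There are two decompositions of $f$.
\begin{enumerate}
\item[(a)] $f\simeq_n\sum_jf_j+\mathrm{Err}(e^{-cn}m)$, where the $f_j$ have size at most $2R/3$ and $\sum_jm_{2R/3}(f_j)\leq(1+e^{-cn})m$.
\item[(b)] $f\simeq_nv\bar r_z+f_1+\mathrm{Err}(e^{-cn}m)$, where $m_R(f_1)\leq(1-R^{-C_*})m$ for a constant $C_*$. Here $0\leq v\leq2m$, $z\in A^{Cn}$ and $t\cdot z\geq\fr A+n$.
\end{enumerate}
In both, each $f_j$ is a positive source on a set $A_j\subset A^{Cn}$ with $\fr A_j\geq\fr A$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:smooth} with $K_1=C_1n$. Since $\|f\|\leq e^{C_0n}m$, the error has order $e^{-n}m$ if $C_1$ is large. We obtain an increasing $f'$ with $\VV(f')\leq2m$ and $\|f'\|\leq e^{(C_0+2C_1)n}m$.

Next let $K_2=2(C_0+2C_1)n/\delta$. For $f'$ and $K_2$, Lemma \ref{lem:peel} gives $I\leq R^Cm$. Apply Lemma \ref{lem:move} with the same $D$ and with $N=n$. We get an increasing source $f''$ on a set $A''\subset A^{Cn}$, with $\fr A''\geq\fr A+K_2$ and
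\[f\simeq_nf''+\mathrm{Err}(e^{-cn}m),\qquad\|f''\|_*\leq e^{2n}m,\qquad\VV(f'')\leq(1+e^{-cn})m.\]
Put $K_3=10n/\delta=C_0n/10$.

For (a), apply Lemma \ref{lem:cut} to $f''$ with $K_3$, subdividing the larger of the two widths of $A''$. There are at most $R$ pieces, each of size at most $R/2+CR^{2/3}$. They satisfy $\|f_j\|\leq2e^{2n}m\,e^{\fr A_j-\fr A''}$. Those with $\fr A_j<\fr A$ are small enough to join the error. The others have total value at most $(1+e^{-cn})m$ and total norm at most $e^{3n}m$. This proves (a).

For (b), apply Lemma \ref{lem:peel} to $f''$ with $K_3$, and put $f_1=f''-v\bar r_z$. Then $v\geq R^{-C}\VV(f'')-e^{-3n}m$ and $\|f_1\|\leq e^{4K_3+3n}m$. Hence $m_R(f_1)\leq(1-R^{-C}+e^{-cn})m$.
\end{proof}

Let $\gamma(x)=e^{t\cdot x}\Gamma(x)$, and let $\mathsf u$ be the uniform distribution on the vertices of $\Lambda_1$. Convolutions are sums over $a\ZZ^2$.

\begin{proposition}\label{prop:ren}
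For every sufficiently small constant $\kappa>0$,
\begin{equation}\label{eq:ren}
\gamma=\chi+P*\gamma,\qquad P=\mathsf u*(P_1+P_2),
\end{equation}
where $P_1\geq0$, the function $\mathsf u*P_1$ is supported in $\{t\cdot z\geq1\}$, and
\[|\chi(x)|\leq C_\kappa e^{-\kappa|x|},\qquad\sum_zP_1(z)e^{\kappa|z|}\leq C/\kappa,\qquad\sum_z|P_2(z)|e^{\kappa|z|}\leq\kappa^{10}.\]
\end{proposition}
\begin{proof}
Every source $f$ on $A$ is a difference of two positive sources of norm at most $\|f\|$. Indeed, if $f_\pm$ are its positive and negative parts, take $\frac12\|f\|_1\,1_{\sigma_A\equiv+}/\PP(\sigma_A\equiv+)-f_\mp$.

Define $R_0$ by $\kappa=R_0^{-C_*-1}$. We build a tree whose nodes carry a sign and a triple $(f,A,R)$. Here $f$ is positive, $A$ has size at most $R$, and $R\geq R_0$. The weight of a node is
\[\mathcal N=m_R(f)\,e^{\kappa(R+\rad A)}.\]
The root is $(r_0,\Lambda_1,R_0)$, with sign $+$ and weight at most $C$. If $R>2R_0$, use Proposition \ref{prop:step}(a) and give the children $f_j$ the parameter $2R/3$. If $R\leq2R_0$, use (b), record the term $v\bar r_z$, and give the child $f_1$ the parameter $R+Cn$. Call these children \emph{regular}. Relative to their parent, their total weight is at most
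\[(1+e^{-cn})e^{-\kappa R/3+C\kappa n}\qquad\text{or}\qquad(1-R^{-C_*})e^{C\kappa n},\]
respectively. For large $R_0$, both are at most $1-2\kappa$.

Split each source in group $k$ of the error into two positive sources of opposite signs. These are the \emph{error} children, with parameter $R+C(n+k)$. By \eqref{eq:val}, their relative weight is at most
\[\sum_k(R+k)^Ce^{-cn-\delta k+C\kappa(n+k)}\leq e^{-cR_0^{1/3}}\leq\kappa^{13}.\]
So the total weight shrinks by a factor $1-\kappa$ in each generation. The whole tree has weight at most $C/\kappa$. The error children and all their descendants have weight at most $C\kappa^{11}$.

At each node, the recorded term satisfies $ve^{\kappa|z|}\leq2\mathcal N$. Since $e^{Cn}\leq C_\kappa e^{\kappa R}$, the difference in \eqref{eq:contact} is at most $C_\kappa\mathcal Ne^{-t\cdot x-\kappa|x|}$. By \eqref{eq:phi}, $|\varphi_f(x)|e^{t\cdot x}\leq C_\kappa\mathcal N$, so the contribution of generation $j$ tends to zero as $j\to\infty$. Summing over the tree gives \eqref{eq:ren}. Here $P_1$ collects the terms recorded along purely regular lines of descent, and $P_2$ collects the others. Along regular lines the sign is $+$ and $\fr A\geq0$. So $P_1\geq0$, and $P_1$ is supported in $\{t\cdot z\geq R_0^{1/3}\}$.
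\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:gap}}\label{sec:proof}
The kernel $P$ may have a small negative part, so we solve \eqref{eq:ren} by Fourier analysis. Write $\hat P(w)=\sum_zP(z)e^{w\cdot z}$. Let $t'\in\partial\mathcal K$ with $|t'-t|<\kappa/2$. Multiply \eqref{eq:ren} by $e^{-t\cdot x}$ and apply the functional $\VV$ associated with $t'$. This gives
\begin{equation}\label{eq:curve}
\hat P(t'-t)=1.
\end{equation}
In particular $Q=P_1+P_2$ has total mass $1$. For real $k$,
\[|\hat Q(ik)|^2=1-\sum_{z,z'}Q(z)Q(z')\big(1-\cos k\cdot(z-z')\big)\leq1+C\kappa^7\min\{|k|^2,1\}.\]
On $[-\pi L,\pi L]^2$ we have $|\hat{\mathsf u}(ik)|\leq1-c\min\{|k|^2,1\}$. We now fix $\kappa$ so small that, on this square,
\begin{equation}\label{eq:four}
|\hat P(ik)|\leq1-c\min\{|k|^2,1\}.
\end{equation}
Let $\mu$ and $\Sigma$ be the mean and covariance matrix of $P$. By \eqref{eq:four}, the eigenvalues of $\Sigma$ are of order $1$. By Proposition \ref{prop:ren}, $t\cdot\mu\asymp|\mu|\asymp1$.

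\begin{lemma}\label{lem:res}
The number $\bar\chi:=a^2\sum_x\chi(x)$ satisfies $\bar\chi\asymp1$.
\end{lemma}
\begin{proof}
The upper bound is clear. By \eqref{eq:ren}, for small $\theta>0$,
\[a^2\sum_x\gamma(x)e^{-\theta t\cdot x}=\frac{a^2\hat\chi(-\theta t)}{1-\hat P(-\theta t)}=\frac{\bar\chi}{\theta\,t\cdot\mu}+J(\theta).\]
Here $J$ is analytic and bounded by $C$ in a disc $|\theta|<4\epsilon$, with $\epsilon$ a constant. Differentiate $k$ times at $\theta=\epsilon$, with $k$ even. Cauchy's estimate gives
\[a^2\sum_x\gamma(x)\frac{(\epsilon\,t\cdot x)^k}{k!}e^{-\epsilon\,t\cdot x}\leq\frac{\bar\chi}{\epsilon\,t\cdot\mu}+C3^{-k}.\]
Only terms with $|x|\leq3$ can be negative, and they contribute $O(C^k/k!)$. Apply Lemma \ref{lem:peel} to $r_0$ with $R=K$ large. Since $\VV(r_0)=1$, it gives a point $z$ with $t\cdot z\asymp K$ and $\gamma(z)\geq K^{-C}$. By Lemma \ref{lem:har}, such a bound holds on all of $\Lambda_1(z)$. Take $k$ within $1$ of $\epsilon\,t\cdot z$. Then $\bar\chi/(\epsilon\,t\cdot\mu)\geq K^{-C}-Ce^{-cK}$, and we choose $K$ to be a large constant.
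\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:curve} and the implicit function theorem, $\partial\mathcal K$ is analytic near $t$, with outer normal $\mu$ and positive curvature. Hence its support function $\nu$ is analytic away from $0$. Given $x$, choose the $t$ at which the normal points in the direction of $x$. Then $t\cdot x=\nu(x)$, and $x=j_0\mu$ with $j_0\asymp|x|$.

For $\epsilon=c\kappa$, Proposition \ref{prop:ren} gives
\[\sum_z|P(z)|e^{-\epsilon t\cdot z}\leq(1+\kappa^{10})e^{-\epsilon}+C\kappa^{10}<1.\]
Since $\gamma(x)e^{-\epsilon t\cdot x}$ is bounded, iterating \eqref{eq:ren} yields $\gamma=\sum_{j\geq0}\chi*P^{*j}$. The terms $j=0,1$ are $O(e^{-c|x|})$.

Let $N_j$ be the centred Gaussian density with covariance $j\Sigma$. For $j\geq2$ we claim that
\[a^{-2}P^{*j}(y)=N_j(y-j\mu)+O\big(j^{-3/2}e^{-c|y-j\mu|/\sqrt j}\big).\]
To see this, invert the Fourier transform along $w+ik$, where $w$ has length $c/\sqrt j$ and the direction of $y-j\mu$. For $|k|$ below a small constant, use $\log\hat P(w')=\mu\cdot w'+\frac12w'\cdot\Sigma w'+O(|w'|^3)$. For the other $k$, \eqref{eq:four} gives $|\hat P(w+ik)|e^{-w\cdot\mu}\leq1-c$. The factor $\mathsf u$ and Plancherel's identity give $\int|\hat P(w+ik)|^2dk\leq C$. So these $k$ contribute $O(e^{-cj}e^{-w\cdot(y-j\mu)})$, uniformly in $a$. This proves the claim.

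Convolving with $\chi$, we find that $\chi*P^{*j}(x)=\bar\chi N_j(x-j\mu)$, with an error of the same form. Since $x-j\mu=(j_0-j)\mu$, the errors sum to $O(1/j_0)$. Laplace's method gives
\[\gamma(x)=\bar\chi\,\big(2\pi j_0\det\Sigma\;\mu\cdot\Sigma^{-1}\mu\big)^{-1/2}+O(1/|x|).\]
By Lemma \ref{lem:res}, the main term is $|x|^{-1/2}$ times a factor of order $1$, which depends on $x$ only through its direction. Recall that $G(Lx)=\bar\pi^2e^{-\nu(x)}\gamma(x)$ for $|x|>3$. Return to the original lattice and put $\nu_{p,h}=\nu/L$. We obtain \eqref{eq:main} and \eqref{eq:two} at distances at least $bL$, for a large constant $b$. The remaining distances are covered by \eqref{eq:short}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Let $e_1=(1,0)$. By reflection symmetry, $t=\nu(e_1)e_1$ lies in $\partial\mathcal K$. Consider $\gamma-\chi-P*\chi$, and sum it over the second coordinate with weight $a$. By \eqref{eq:ren}, the result at first coordinate $x_1$ equals
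\[\frac1{2\pi}\int_{-\pi L}^{\pi L}\frac{a^2\hat\chi\,\hat P^2}{1-\hat P}(we_1)\,e^{-wx_1}\,dk,\qquad w=-c+ik.\]
The integrand is periodic in $k$. By \eqref{eq:four} and $t\cdot\mu\asymp1$, its only pole with $|\mathrm{Re}\,w|\leq c$ is a simple one at $w=0$, if $c$ is small. Move the contour to $\mathrm{Re}\,w=c$. There $|1-\hat P|$ is bounded below, and $\int|\hat P(we_1)|^2dk\leq C$ by Plancherel's identity. Hence, for $x_1\geq0$,
\[a\sum_y\gamma((x_1,y))=\frac{\bar\chi}{\mu\cdot e_1}+O(e^{-cx_1}).\]
This is the theorem for $n>3L$, with $Z_{p,h}=L\bar\pi^2\bar\chi/(\mu\cdot e_1)$. For $L\leq n\leq3L$ it follows from \eqref{eq:two}.
\end{proof}

\end{document}
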